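# On the Uniform abc Problem in Number Fields and the Approximation of 1 by S-Units

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the theorem of Stewart and Yu on the abc problem to all number fields, with a bound which is polynomial in the discriminant and singly exponential in the degree. This follows from a new estimate for S-unit equations. The main tool is a lower bound for linear forms in logarithms in which the regulator replaces the product of the heights.

## § 1. A Uniform Version of the Theorem of Stewart and Yu

In 1986 C.L. Stewart and R. Tijdeman [18] proved that coprime nonzero integers with $a_1+a_2+a_3=0$ satisfy $\log\max|a_i|\ll N^{15}$, where $N$ is the product of the primes dividing $a_1a_2a_3$. Stewart and K. Yu [19] later reached
$$\log\max|a_i|\ll N^{1/3}(\log N)^3. \tag{1}$$

Let $K$ be a number field of degree $d$, and let $D$ be the absolute value of its discriminant. For a place $v$ of local degree $d_v$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\mathbb Q$, and put $\|\cdot\|_v=|\cdot|_v^{d_v}$. Let $Nv$ be the cardinality of the residue field if $v$ is finite, and $Nv=1$ otherwise. The absolute logarithmic height is
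$$h(a_1:\cdots:a_m)=\frac1d\sum_v\log\max_i\|a_i\|_v,\qquad h(a)=h(1:a).$$
The *radical* $N$ of a triple in $K^\times$ is the product of the $Nv$ over the finite places where the three absolute values are not all equal.

The uniform abc conjecture, in the form used by A. Granville and H.M. Stark [8] (see also [15]), predicts that $a_1+a_2+a_3=0$ implies
$$e^{d\,h(a_1:a_2:a_3)}\le C(\varepsilon)^d(DN)^{1+\varepsilon}. \tag{2}$$
The counterpart of the theorem of Stewart and Tijdeman would be a positive answer to the following question.

> (?) *Is there an absolute constant $C$ such that $d\,h(a_1:a_2:a_3)\le(2DN)^C$ for all number fields and all such triples?*

For a fixed field, a bound polynomial in $N$ is due to A. Surroca [20]. K. Győry [9] obtained the exponent $1+\varepsilon$, and versions of (1) over a fixed field were given by Győry [11] and A. Scoones [17]. The constants in these results are not bounded by a fixed power of $D$, and to our knowledge (?) has remained open. We answer it, and keep the exponent of (1).

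**Theorem 1.** *For each $\varepsilon>0$ there is an effectively computable number $C(\varepsilon)$, depending only on $\varepsilon$, with the following property. For any number field $K$ and any $a_1,a_2,a_3\in K^\times$ with sum zero,*
$$d\,h(a_1:a_2:a_3)\le C(\varepsilon)^d\,D^{1/2+\varepsilon}\,N^{1/3+\varepsilon}.$$

**Remark 1.** Minkowski's bound gives $d\ll\log(2D)$, so the answer to (?) is yes. In particular, if $x$ and $1-x$ are both units of $K$, then $h(x)\le(2D)^C$ with $C$ absolute.

**Remark 2.** Theorem 1 is one exponential away from (2), and for $K=\mathbb Q$ it adds nothing to (1). What is new is the dependence on the field.

## § 2. Unit Equations and Approximation of 1 by S-Units

Let $S$ be a set of $s$ places of $K$ containing the Archimedean ones, so that $d\le2s$, and let $U_S$ be the group of $S$-units. For any $v\in S$, the vectors $(\log\|u\|_w)_{w\in S\setminus\{v\}}$, $u\in U_S$, form a lattice in $\mathbb R^{s-1}$. Its covolume is the $S$-regulator $R_S$, with $R_S=1$ if $s=1$. Put
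$$R=\max\{1,R_S\}.$$
List the norms of the finite places of $S$ in decreasing order, with repetitions. Let $P$ be the third term, or $P=1$ if there are fewer than three.

**Theorem 2.** *There is an effectively computable absolute constant $C_2$ with the following property. Let $\alpha_1,\alpha_2\in K^\times$ and $H\ge\max\{1,h(\alpha_1),h(\alpha_2)\}$. Every solution of*
$$\alpha_1x_1+\alpha_2x_2=1,\qquad x_1,x_2\in U_S,$$
*satisfies*
$$\max\{h(x_1),h(x_2)\}\le C_2^s\,PRH\,(\log 2PR)^2.$$

**Remark 1.** Following Y. Bugeaud and Győry [5], two kinds of estimates have been obtained. Apart from logarithmic factors, they have in place of $C_2^s$:

- a factor $(cds)^{2s}$, in the work of Győry and Yu [12] as refined by S. Le Fourn [13], who introduced the third largest norm;
- a factor $(cd)^{cs}\max\{h_K,R_K\}^{s_0+c}$, in [12] and [10].

Here $c$ is absolute, $h_K$ and $R_K$ are the class number and the regulator, and $s_0$ is the number of finite places in $S$. Neither factor is polynomial in $DN$ uniformly in $K$. Even for fixed $d$, neither gives the two exponents of Theorem 1 simultaneously.

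Theorem 2 is a consequence of the next statement.

**Theorem 3.** *There is an effectively computable absolute constant $C_3$ with the following property. Let $v\in S$, $\alpha\in K^\times$ and $\xi\in\alpha U_S$, with $\xi\ne1$. Let $H$ and $B$ satisfy*
$$H\ge\max\{1,h(\alpha)\},\qquad B\ge\max\{e,\,h(\xi)/H\}.$$
*Then*
$$\log\|\xi-1\|_v\ge-C_3^s\,Nv\,RH\,(\log B)^2.$$

**Remark 2.** The usual approach is to choose fundamental $S$-units $u_i$ and apply the estimates of E.M. Matveev [16] and Yu [23], which involve $\prod_i d\,h(u_i)$. This product may be much larger than $C^sR$. In an infinite class field tower of totally real fields one has $R_K\le C^d$. However, by a theorem of Schinzel, the heights of totally real units other than $\pm1$ are bounded away from zero, so the product is at least $(d/C)^{d-1}$. We therefore run Baker's method with no choice of fundamental units, using all the points of the unit lattice which lie in a cube.

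**Remark 3.** The other ingredients are known. We use the Kummer descent of A. Baker and Stark [1], in the form developed in [21] and [23], and N.I. Fel'dman's binomial polynomials [7]. We also use Matveev's device [16] of confining the exponents to a thin slab by the box principle, together with its $p$-adic analogue [23].

**Remark 4.** The classical estimates have $\log B$ where we have $(\log B)^2$. For bounded $s$ they are therefore slightly sharper than ours. We have not computed $C_2$ and $C_3$.

## § 3. Proofs

We first deduce Theorem 1 from Theorem 2, and Theorem 2 from Theorem 3. The letters $c,c_1,c_2,\dots$ denote effectively computable absolute constants; the value of $c$ may change from line to line.

### 3.1. Proof of Theorem 1

Let $S$ consist of the Archimedean places and the $s_0$ places which occur in $N$. Then $s\le d+s_0$ and $P\le N^{1/3}$. Theorem 2, applied to the $S$-units $-a_1/a_3$ and $-a_2/a_3$, gives
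$$d\,h(a_1:a_2:a_3)\le c^{s}PR(\log2PR)^2.$$
One has $R_S\le h_KR_K\prod\log Nv$, where the product is over the finite places of $S$ ([5], Lemma 3). Hence
$$c^sR\le c^d\max\{1,h_KR_K\}\prod\bigl(c\log(3Nv)\bigr).$$

Choose $x_0=x_0(\varepsilon)$ such that $c\log(3x)\le x^\varepsilon$ for $x\ge x_0$. At most $dx_0$ finite places have norm below $x_0$, so the last product is at most $C(\varepsilon)^dN^\varepsilon$.

For $d\ge2$, the residue of $\zeta_K$ at $1$ is at most $\bigl(e\log D/(2d-2)\bigr)^{d-1}$ by [14], hence at most $C(\varepsilon)^dD^\varepsilon$. Since $K$ contains at most $2d^2$ roots of unity, the class number formula gives $h_KR_K\le C(\varepsilon)^dD^{1/2+\varepsilon}$. This also holds for $d=1$.

Finally $(\log2PR)^2\le C(\varepsilon)(PR)^\varepsilon$. Replacing $\varepsilon$ by a smaller number completes the proof. ∎

### 3.2. Proof of Theorem 2

We follow Le Fourn's argument [13]. Let $(u_1,u_2,u_3)$ be a permutation of $(\alpha_1x_1,\alpha_2x_2,-1)$, and put $h=h(u_1:u_2:u_3)$. At a finite place the largest of the three absolute values is attained at least twice. We may therefore number the $u_i$ so that $u_3$ attains it at the two finite places of $S$ of largest norm (at all of them, if there are fewer than two).

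By the product formula,
$$dh=\sum_wm_w,\qquad m_w=\log\max_i\|u_i/u_3\|_w\ge0.$$
For $w\notin S$, the number $m_w$ is unchanged if $x_1$ and $x_2$ are replaced by $1$. These places thus contribute at most $d\,h(\alpha_1:\alpha_2:1)\le2dH$.

For $w\in S$ we have $m_w=0$ unless $Nw\le P$. Put $\xi=-u_1/u_2$, so that $\xi-1=u_3/u_2\neq0$. Then
$$m_w\le d_w\log2+\max\{0,-\log\|\xi-1\|_w\}.$$
Moreover $h(\xi)\le h$, and $\xi\in\alpha U_S$ with $h(\alpha)\le2H$. Theorem 3, with $B=\max\{e,h/H\}$, yields
$$B\le c^sPR(\log B)^2.$$
It follows that $\log B\le cs\log(2PR)$, and then $B\le c^sPR(\log2PR)^2$. We conclude by means of $h(x_i)\le h+H$. ∎

### 3.3. Auxiliary results

We need four standard facts.

**(A)** *Liouville's inequality* ([22], Chap. 3). If $\beta\neq0$ lies in a number field $L$ and $w$ is a place of $L$, then $\log|\beta|_w$ and $\log\|\beta\|_w$ are both at least $-[L:\mathbb Q]h(\beta)$.

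**(B)** *Siegel's lemma* ([3], Theorem 2.9.19). Consider at most $m$ homogeneous linear equations over $K$ in $2dm$ unknowns. Assume that each nonzero equation has projective height at most $h_0\ge0$. Then there is a nonzero solution in rational integers of absolute value at most $(2dm)^{1/2}e^{h_0}$.

**(C)** *Mahler's theorem on polar lattices* ([6], Chap. VIII, § 5). Let $\mathcal L$ be a lattice of rank $n$, and let $\nu$ be a norm on $\mathcal L\otimes\mathbb R$ with $\nu\ge\nu_0>0$ on $\mathcal L\setminus\{0\}$. Then there are $n$ independent homomorphisms $\chi:\mathcal L\to\mathbb Z$ such that $|\chi|\le n!\,\nu/\nu_0$.

**(D)** *Small heights* [2]. A nonzero algebraic number $\gamma$ of degree $k$ which is not a root of unity satisfies $k\,h(\gamma)\ge1/(ck^2)$.

**Lemma 1.** *Let $L\subset F$ be fields of characteristic zero and $q$ a prime. Assume that the $q$-th roots of unity of $F$ lie in $L$. Let $\beta_1,\dots,\beta_m\in F^\times$ satisfy $\beta_i^q\in L$, and $\beta_i/\beta_j\notin L$ for $i\ne j$. Then the $\beta_i$ are linearly independent over $L$.*

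*Proof.* Let $\beta=\beta_i/\beta_j$ with $i\neq j$. The polynomial $Z^q-\beta^q$ has no root in $L$. As $q$ is prime, it is irreducible, so $\beta$ has trace zero. Divide a linear relation by $\beta_j$ and take the trace: the coefficient of $\beta_j$ vanishes. ∎

**Lemma 2.** *Let $q\in\{2,3\}$, let $E>1$, and let $m,t$ be positive integers. Let $x_1<\dots<x_m$ be integers in $[0,3m]$ forming an arithmetic progression of difference $1$ or $q$. Let $z\in[0,3m]$ with $qz\in\mathbb Z$. Assume that $|f^{(l)}(x_i)/l!|\le\epsilon$ for all $i$ and all $l<t$.*

*(a) If $f$ is an entire function on $\mathbb C$, then*
$$|f(z)|\le2E^{-mt}\max_{|u|\le6Em}|f(u)|+10^{4mt}\epsilon.$$

*(b) If $f(u)=\sum b_ku^k$ has coefficients in a $p$-adic field, with $p\ne q$ and $|b_k|\le E^{-k}$, then*
$$|f(z)|\le\max\{E^{-mt},\,2^{mt}\epsilon\}.$$

*Proof.* Put $\Pi(u)=\prod(u-x_i)^t$, and let $G$ be the polynomial of degree $<mt$ such that $f-G$ is divisible by $\Pi$.

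In case (a), we have
$$f(z)-G(z)=\frac1{2\pi i}\int_{|u|=3m(E+1)}\frac{\Pi(z)f(u)}{\Pi(u)(u-z)}\,du,$$
which is bounded by the first term of the estimate. In case (b), divide each $u^k$ by $\Pi$. The quotient lies in $\mathbb Z[u]$ and is zero for $k<mt$. Since $z\in\mathbb Z_p$, we get $|f(z)-G(z)|\le E^{-mt}$.

Let $L_i$ be the Lagrange polynomials of the points $x_i$, and let $a_{ik}$ be the $k$-th Taylor coefficient of $L_i^{-t}$ at $x_i$. Then
$$G(z)=\sum_{i=1}^m\ \sum_{l+k<t}\frac{f^{(l)}(x_i)}{l!}\,a_{ik}(z-x_i)^{l+k}L_i(z)^t.$$
Each $a_{ik}$ is a sum of at most $2^{mt}$ terms. Each term is, up to sign, a product of $k$ numbers $1/(x_i-x_j)$.

In case (a), we have $|a_{ik}|\le2^{mt}$, $|z-x_i|^{l+k}\le3^{mt}$ and
$$|L_i(z)|\le\frac{(3m)^{m-1}}{(i-1)!\,(m-i)!}\le\frac{(6m)^{m-1}}{(m-1)!}\le e^{6m}.$$
The sum has at most $4^{mt}$ terms, and $24e^6<10^4$.

In case (b), we have $|a_{ik}|\le m^t\le2^{mt}$. The polynomial $L_i$ takes integer values on the whole progression, which is dense in $\mathbb Z_p$. Hence $|L_i(z)|\le1$. ∎

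### 3.4. Proof of Theorem 3

If $\alpha\in U_S$, we may replace $(\alpha,H,B)$ by $(1,1,BH)$, because $(\log BH)^2\le2H(\log B)^2$. So we assume that either $\alpha=H=1$, or $\alpha\notin U_S$. In the second case no positive power of $\alpha$ is an $S$-unit. The group $\Gamma$ generated by $\alpha$ and $U_S$ has rank $\rho=s-1$ in the first case and $\rho=s$ in the second.

Let $c_0$ be an absolute constant, sufficiently large with respect to all the constants $c,c_1,c_2,\dots$, none of which depends on it. Define
$$Q=Nv\,RH,\qquad M=\lceil c_0s^3\log B\rceil,\qquad X=\lceil c_0^sQ\rceil M,\qquad T=600X.$$

**Step 1. The lattice of logarithms.**

If $v$ is Archimedean, embed $K$ in $F=\mathbb C$ by means of $v$, and put
$$\delta=1,\qquad q=2,\qquad E=e^s,\qquad \mathcal U=\mathbb C.$$
If $v$ lies above $p$, let $F=K_v$. Take $q=2$ if $p\ne2$ and $q=3$ if $p=2$, and put
$$\delta=d_v,\qquad E=e^{s/\delta},\qquad \mathcal U=\{z\in F:\ |z|\le p^{-1/(p-1)}E^{-1}\}.$$
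Here $|\cdot|$ is the absolute value of $F$. In the finite case the exponential is an isometric isomorphism from $\mathcal U$ onto the multiplicative group $1+\mathcal U$. Since $p^{\delta/(p-1)}\le2^d\le4^s$, this group has index at most $(4e)^sNv$ in the group of units of $F$.

Let $K'$ be generated over $K$ by the $q$-th roots of unity of $F$, so that $[K':K]\le2$. Let $\Gamma'$ be the group of elements of $K'$ having a positive power in $\Gamma$. By Dirichlet's theorem it is finitely generated, of rank $\rho$. Define
$$\mathcal L=\{\lambda\in\mathcal U:\ e^\lambda\in\Gamma'\}.$$
This is a free $\mathbb Z$-module. Its rank is $n=\rho+1$ if $v$ is Archimedean. It is $n=\rho-1$ if $v$ is finite, since $v\in S$. Thus $s-2\le n\le s+1$. By construction,
$$\lambda\in\mathcal L\ \text{ and }\ e^{\lambda/q}\in K'\quad\Longrightarrow\quad\lambda\in q\mathcal L. \tag{3}$$

Put $\nu(\lambda)=d\,h(e^\lambda)+|\lambda|$ if $v$ is Archimedean, and $\nu(\lambda)=d\,h(e^\lambda)$ otherwise. The height is proportional to the $\ell^1$ norm of the logarithmic embedding, so $\nu$ extends to a norm on $\mathcal L\otimes\mathbb R$. We have
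$$\nu(\lambda)\ge\frac1{c_1s^2}\qquad(\lambda\in\mathcal L\setminus\{0\}). \tag{4}$$
Indeed, this follows from (D) unless $e^\lambda$ is a root of unity. In that case $v$ is Archimedean and $|\lambda|\ge\pi/d^2$.

We may assume $\|\xi-1\|_v\le(4e)^{-s}$. Then $\xi=e^\Lambda$ with $\Lambda\in\mathcal L$, $\Lambda\ne0$ and $|\Lambda|\le\min\{1,2|\xi-1|\}$. In particular $n\ge1$ and $\nu(\Lambda)\le3sHB$. Since $MX\le8c_0^{s+2}s^6Q(\log B)^2$, it suffices to derive a contradiction from the assumption
$$\delta\log|\Lambda|\le-c_0^sMX. \tag{5}$$

**Step 2. The set of exponents.**

By averaging, some cube of side $X/(4s)$ in $\mathbb R^{s-1}$, with edges parallel to the axes, contains at least $(X/4s)^{s-1}/R$ points of the unit lattice. Choose one $S$-unit above each of these points. For two such units $u$ and $u'$ we have
$$\bigl|\log\|u/u'\|_w\bigr|\le\frac X{4s}\quad(w\in S,\ w\ne v),\qquad\bigl|\log\|u/u'\|_v\bigr|\le\frac X4.$$
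The projective point having all these units as coordinates therefore has height at most $X/(2d)$.

If $\alpha\notin U_S$, multiply these units by the powers $\alpha^l$ with $0\le l\le X/(4sH)$. In both cases we obtain a set $\mathcal G\subset\Gamma$ such that
$$\operatorname{Card}\mathcal G\ge\frac{(X/4s)^\rho}{RH},\qquad d\,h\bigl((\gamma)_{\gamma\in\mathcal G}\bigr)\le X.$$
In particular the numbers $\log\|\gamma\|_v$ lie in an interval of length $X$.

If $v$ is finite, these numbers take at most $2X$ values. So a proportion at least $1/\bigl(2X(4e)^sNv\bigr)$ of $\mathcal G$ lies in one coset of $1+\mathcal U$. Divide these elements by one of them, and let $A\subset\mathcal L$ be the set of logarithms of the quotients.

If $v$ is Archimedean, put $Y=X/E$. For a proportion at least $1/(2E)$ of $\mathcal G$, the numbers $\log|\gamma|$ lie in one interval of length $Y$. Divide these elements by one of them, and let $A$ be the set of all logarithms of the quotients with imaginary part in $[-Y,Y]$. Each quotient has at least $Y/(2\pi)$ such logarithms, and $|\lambda|\le2Y$ on $A$.

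In both cases
$$\operatorname{Card}A\ge c_2^{-s}\Bigl(\frac Xs\Bigr)^{n-1}\frac XQ\ge\Bigl(\frac{c_0}{c_2}\Bigr)^sM\Bigl(\frac Xs\Bigr)^{n-1}. \tag{6}$$
For $\lambda\in A$ we have $e^\lambda\in K$ and $\nu(\lambda)\le2X$. Furthermore,
$$d\,h\bigl((e^\lambda)_{\lambda\in A}\bigr)\le X. \tag{7}$$

**Step 3. Coordinates modulo $\Lambda$.**

Put $\kappa=c_1s^2(s+1)!$, where we may assume $c_1\ge1$, and $W=\lceil12s\kappa^2BX\rceil$. We construct homomorphisms $\varphi_0,\dots,\varphi_{n-1}:\mathcal L\to\mathbb Q$ with the following properties:

- $\varphi_0(\Lambda)=1$, and $|\varphi_0(\lambda)|_v\le W$ on $A$;
- $\varphi_1,\dots,\varphi_{n-1}$ form a basis of the space of homomorphisms which vanish at $\Lambda$, and their values on $A$ are integers in $[-W,W]$.

Suppose $\alpha=H=1$. By (C) and (4), there are independent $\chi_0,\dots,\chi_{n-1}:\mathcal L\to\mathbb Z$ bounded by $\kappa\nu$. Number them so that $b=\chi_0(\Lambda)\ne0$, and set
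$$\varphi_0=\chi_0/b,\qquad\varphi_i=b\chi_i-\chi_i(\Lambda)\chi_0.$$

Suppose $\alpha\notin U_S$. Let $\varphi_0(\lambda)\in\mathbb Q$ be the exponent of $\alpha$ in $e^\lambda$, computed in $\Gamma'\otimes\mathbb Q=\Gamma\otimes\mathbb Q$. On $A$ it is an integer of size at most $X/(4sH)$. Apply (C) to the kernel of $\varphi_0$ to get $\chi_1,\dots,\chi_{n-1}$, extend these by $\mathbb Q$-linearity, and set
$$\varphi_i(\lambda)=\chi_i\bigl(\lambda-\varphi_0(\lambda)\Lambda\bigr).$$
For $\lambda\in A$ the argument lies in $\mathcal L$ and has norm at most $3BX$. The required bounds follow in both cases.

By a *polynomial* we now mean a polynomial in $\varphi_1,\dots,\varphi_{n-1}$ with coefficients in $F$, viewed as a function on $\mathcal L$. The function
$$\tilde\lambda=\lambda-\varphi_0(\lambda)\Lambda$$
is a homomorphism from $\mathcal L$ to $F$ which vanishes at $\Lambda$. It is therefore a polynomial of degree at most $1$.

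The polynomials of degree at most $T'$ are spanned by the products
$$\psi_{\mathbf k}=\prod_{i=1}^{n-1}\binom{\varphi_i}{k_i},\qquad|\mathbf k|=k_1+\dots+k_{n-1}\le T'.$$
For $|\mathbf k|\le T$, the values of $\psi_{\mathbf k}$ on $A$ are integers of size at most
$$\binom{n(W+T)}{|\mathbf k|}\le\bigl(en(1+W/T)\bigr)^T\le e^\Psi,\qquad\Psi=c_3s^2X\log B.$$

**Step 4. The auxiliary function.**

The number of $\mathbf k$ with $|\mathbf k|\le T$ is $J=\binom{T+n-1}{n-1}$. If $n\ge2$, then $s/4\le n-1\le s$. In all cases, therefore,
$$J\le c^s(X/s)^{n-1}.$$
By (6), we may shrink $A$ so that it has exactly $2dMJ$ elements. Then $\log\operatorname{Card}A\le cX$.

Consider the $MJ$ equations
$$\sum_{\lambda\in A}p_\lambda\psi_{\mathbf k}(\lambda)e^{\lambda x}=0\qquad(|\mathbf k|\le T,\ x=0,\dots,M-1). \tag{8}$$
By (7), their heights are at most $\Psi+MX/d$. So (B) provides rational integers $p_\lambda$, not all zero, which satisfy (8). Define
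$$\Sigma=\max_{|\mathbf k|\le T}\sum_{\lambda\in A}|p_\lambda\psi_{\mathbf k}(\lambda)|_\infty.$$
The bound in (B) gives
$$d\log\Sigma\le MX+d\Bigl(\tfrac32\log\operatorname{Card}A+2\Psi\Bigr)\le MX+cs^3X\log B\le2MX. \tag{9}$$

Put $\tau=100X/s$, and for $j\ge0$ define
$$T_j=T-(n+1)\sum_{i<j}\lfloor\tau/q^i\rfloor.$$
Since $n+1\le3s$, all the $T_j$ are nonnegative. Consider the following assertion.

> $(P_j)$ *There are a set $A_j\subset A$ on which $p_\lambda\ne0$, contained in one class modulo $q^j\mathcal L$, and an element $\lambda_j\in A_j$, with the following property. Write $\mu=(\lambda-\lambda_j)/q^j\in\mathcal L$. Then all the functions*
> $$f_\psi(z)=\sum_{\lambda\in A_j}p_\lambda\psi(\lambda)e^{\mu z},\qquad\deg\psi\le T_j,$$
> *vanish on a common progression of $q^jM$ integers in $[0,q^{j+1}M]$, of difference $1$ or $q$.*

Assertion $(P_0)$ follows from (8).

If $(P_j)$ holds, then $A_j$ has at least two elements, since otherwise $f_1$ would be a nonzero constant. Their difference lies in $q^j\mathcal L$ and has norm at most $4X$. So (4) gives
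$$q^j\le4c_1s^2X. \tag{10}$$
Hence $(P_j)$ fails for large $j$. We shall reach a contradiction by showing that $(P_j)$ implies $(P_{j+1})$. From now on we assume $(P_j)$.

**Step 5. The upper bound.**

Put $t=\lfloor\tau/q^j\rfloor+1$. For $0\le i\le n$ put
$$m=q^{i+j}M,\qquad V=q^iMX,\qquad T'=T_j-i(t-1).$$
Let $(Z_i)$ be the assertion that the $f_\psi$ with $\deg\psi\le T'$ vanish on a common progression of $m$ integers in $[0,qm]$, of difference $1$ or $q$. Thus $(Z_0)$ holds.

Assume $(Z_i)$. Let $\psi=\psi_{\mathbf k}$ with $|\mathbf k|\le T'-t+1$, and let $z\in[0,qm]$ with $qz\in\mathbb Z$. We claim that
$$\delta\log|f_\psi(z)|\le-50V. \tag{11}$$

By the choice of $t$ and by (10),
$$\delta mt\log E=smt\ge100V,\qquad mt\le cs^2V. \tag{12}$$
The function $\tilde\mu=(\tilde\lambda-\tilde\lambda_j)/q^j$ is a polynomial of degree at most $1$. On $A_j$ we have $|\mu-\tilde\mu|\le\eta$, where $\eta=2W|\Lambda|$. From (5), $\log(2W)\le2MX$ and $V\le3^{s+1}MX$, we get
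$$\delta\log\eta\le-\tfrac12c_0^sMX\le-\tfrac16(c_0/3)^sV. \tag{13}$$

For $l<t$ the polynomial $\psi\tilde\mu^l$ has degree at most $T'$. At each point $x$ of the progression we therefore have
$$f_\psi^{(l)}(x)=\sum_{\lambda\in A_j}p_\lambda\psi(\lambda)(\mu^l-\tilde\mu^l)e^{\mu x}.$$

Suppose $v$ is Archimedean. Then $|\mu|\le4X/(Eq^j)$, so $|e^{\mu u}|\le e^{24V}$ for $|u|\le6Em$. By (9), $|f_\psi|\le e^{26V}$ on this disc. Also
$$|\mu^l-\tilde\mu^l|/l!\le\eta\,e^{|\mu|+1}\le\eta\,e^{3V}.$$
Lemma 2(a), with $\epsilon=\eta e^{29V}$, and (12) give
$$|f_\psi(z)|\le2e^{-74V}+\eta\,e^{cs^2V}.$$

Suppose $v$ is finite. Since $\mu\in\mathcal U$, the $k$-th Taylor coefficient of $f_\psi$ has absolute value at most $E^{-k}$. Since $|1/l!|\le2^l$, Lemma 2(b) applies with $\epsilon=2^t\eta$. Together with (12), it gives
$$\delta\log|f_\psi(z)|\le\max\{-100V,\ cs^3V+\delta\log\eta\}.$$

In both cases (11) follows from (13).

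**Step 6. Extrapolation.**

Keep the notation of Step 5. The number $f_\psi(z)$ lies in a subfield of $F$ of degree at most $2g$ over $K$, where $g=1$ if $z\in\mathbb Z$ and $g=q^n$ otherwise. Indeed, in the second case it suffices to adjoin to $K'$ the numbers $e^{\lambda/q}$ for $\lambda$ in a basis of $\mathcal L$. If $v$ is finite, the completion of this subfield is $F$, so its local degree is still $\delta$.

The projective point $(e^{\mu z})_{\lambda\in A_j}$ has a coordinate equal to $1$, and by (7) its height is at most $zX/(dq^j)$. Hence
$$h\bigl(f_\psi(z)\bigr)\le\log\Sigma+\frac{zX}{dq^j}.$$
If $f_\psi(z)\ne0$, then (A) and (9) give
$$\delta\log|f_\psi(z)|\ge-2g\Bigl(2MX+\frac{zX}{q^j}\Bigr). \tag{14}$$

For $i<n$ and an integer $z\in[0,qm]$, the right-hand side is at least $-10V$. By (11), $f_\psi(z)=0$. Thus $(Z_i)$ implies $(Z_{i+1})$, and so $(Z_n)$ holds.

Now take $i=n$ and $z=y/q$, where
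$$y=qx+1,\qquad x=0,\dots,q^{j+1}M-1.$$
Then $zX/q^j\le3MX$, and the right-hand side of (14) is at least $-10q^nMX=-10V$. Consequently
$$f_{\psi_{\mathbf k}}(y/q)=0\qquad(|\mathbf k|\le T_{j+1}). \tag{15}$$

**Step 7. Descent.**

Split $A_j$ into classes $\mathcal C$ modulo $q^{j+1}\mathcal L$. In each class choose an element $\lambda_{\mathcal C}$, and put $\mu_{\mathcal C}=(\lambda_{\mathcal C}-\lambda_j)/q^j$. Then (15) reads
$$\sum_{\mathcal C}e^{y\mu_{\mathcal C}/q}\sum_{\lambda\in\mathcal C}p_\lambda\psi_{\mathbf k}(\lambda)\,e^{y(\lambda-\lambda_{\mathcal C})/q^{j+1}}=0.$$
The inner sums lie in $K'$. Since $y\equiv1\pmod q$, the elements $y\mu_{\mathcal C}$ are pairwise distinct modulo $q\mathcal L$. By (3) and Lemma 1, the numbers $e^{y\mu_{\mathcal C}/q}$ are linearly independent over $K'$. Hence each inner sum vanishes.

Take any class $\mathcal C$ for $A_{j+1}$, with $\lambda_{j+1}=\lambda_{\mathcal C}$. The integers $y$ form a progression of difference $q$ with $q^{j+1}M$ terms, contained in $[0,q^{j+2}M]$. This proves $(P_{j+1})$.

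So $(P_j)$ holds for every $j$, which contradicts (10). Therefore (5) is false, and Theorem 3 follows. ∎
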